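\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\ii}{\sqrt{-1}\,}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mon}{\mathsf{Mon}}
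\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\begin{center}
{\LARGE\bf The energy of hyperk\"ahler metrics\\[1mm]
as a function on the Teichm\"uller space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The curvature of a compact hyperk\"ahler manifold defines a closed
semipositive quaternionic Hermitian form. We call the Monge--Amp\`ere
energy of its potential {\bf the energy} of the metric. We show that the
universal family over a hyperbolic 3-space of periods gives rise to a
hypercomplex manifold, and deduce that the energy is a supersolution of
the conformal Laplacian, up to a characteristic form. Using Shimura curves, we prove
that the mean of the energy over a compact quotient of such a 3-space is
bounded in terms of the dimension alone. For $b_2\geq7$ the same holds for
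the mean over the whole moduli space. The energy controls the curvature and
the diameter, so most of these metrics have bounded geometry,
uniformly in the deformation class. One consequence is that the finiteness of deformation
types extends from $b_2\geq5$ to $b_2\geq4$. For every $b_2$, we also bound the volumes
of trianalytic subvarieties from below, and show that a trianalytic
torus never has flat normal bundle.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Hyperk\"ahler metrics and their periods}

In this paper {\bf a hyperk\"ahler manifold} $M$ is compact and has
holonomy $Sp(n)$; we write $d=2n$ for its complex dimension. The
Bogomolov--Beauville--Fujiki form $q$ on $H^2(M,\R)$ has signature
$(3,b_2-3)$. {\bf The period} of a hyperk\"ahler metric is the positive 3-plane
spanned by its K\"ahler classes $\omega_I,\omega_J,\omega_K$.

Verbitsky's global Torelli theorem \cite{V13} implies that, on a component of the
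Teichm\"uller space, the period determines the metric up to scale \cite{AmV2}. The
monodromy group $\Mon$ is arithmetic, so the moduli space of metrics in a
deformation class is an open subset of full measure in a locally symmetric space of
finite volume. These results do not describe the metric with a
given period. Moreover, the locally symmetric space is built from the lattice
$H^2(M,\Z)$, which is not known in advance. We prove an estimate for the
metrics which does not depend on this lattice.

\subsection{The energy of a hyperk\"ahler metric}

Let $R$ be the curvature of a hyperk\"ahler metric $g$, and put
$\Theta(v,v)=\sum_j|R(v,e_j)|^2$, where $e_j$ is an orthonormal basis. For a
function $f$, let $Df$ be the average of its Hessian over the unit
quaternions. After a unique rescaling of $g$ one has
\begin{equation}\label{normal}
\Theta=g+D\psi,\qquad \int_M\psi=0
\end{equation}
for some function $\psi$ (Subsection \ref{curvform}). We then call $g$
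{\bf normalized}. The volume of a normalized metric lies between two positive
constants depending only on $n$.

\begin{definition}
{\bf The energy} of a normalized metric is
\[
\E=-\sum_{j=0}^n\int_M\psi\,[\Theta^j,g^{n-j}],
\]
where $[\Theta^j,g^{n-j}]$ is the mixed Moore determinant of $j$ copies of
$\Theta$ and $n-j$ copies of $g$.
\end{definition}

The energy is non-negative. We regard it as a $\Mon$-invariant function of the period.

\begin{definition}
A subspace $V\subset H^2(M,\Q)$ is {\bf admissible} if it has signature
$(3,1)$, contains no non-zero isotropic vector, and some positive 3-plane
in $V_\R$ is a period. We denote by $\B_V$ the hyperbolic 3-space of all positive
3-planes in $V_\R$.
\end{definition}

For admissible $V$, a subgroup $\Gamma\subset\Mon$ acts on $\B_V$ freely and cocompactly.
Admissible subspaces exist whenever $b_2\geq7$, and in particular for all
known hyperk\"ahler manifolds. They also exist if $b_2=4$ and $q$ is
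anisotropic (Subsection \ref{periods}). Here is our main result.

\begin{theorem}\label{main}
There is a constant $C(n)$ such that the following holds for every
hyperk\"ahler manifold $M$ of complex dimension $2n$.
\begin{description}
\item[(i)] For every admissible $V$, the mean of $\E$ over $\B_V/\Gamma$ is at most $C(n)$.
\item[(ii)] If $b_2\geq7$, then $\E$ is integrable on the moduli space of
hyperk\"ahler metrics in the deformation class of $M$, and its mean is at most $C(n)$.
\end{description}
\end{theorem}

{\bf Proof:} See Section \ref{mean}. \qed

\medskip

The proof rests on a differential inequality on $\B_V$ (Theorem \ref{super}),
\begin{equation}\label{introineq}
(\Delta+1)\E\leq4(n+1)\beta .
\end{equation}
The integral of $\beta$ over a Shimura curve is, up to a controlled error, a characteristic
number of the corresponding polarized family. We bound that number by
algebraic geometry, with a constant independent of the degree of the
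polarization, and then let the Shimura curves equidistribute.

\subsection{Bounded geometry}

\begin{theorem}\label{geometry}
A normalized hyperk\"ahler metric with $\E\leq E$ satisfies
$\sup|R|+\diam M\leq C(n,E)$.
\end{theorem}

{\bf Proof:} See Section \ref{curv}. \qed

\medskip

Thus, in both cases of Theorem \ref{main}, all metrics outside a set of relative measure
$\delta$ have curvature and diameter at most $C(n,\delta)$.

This bears on the number of deformation types. Huybrechts \cite{Hu} proved
that it is finite once $H^2(M,\Z)$ and its top intersection form are fixed.
Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} proved finiteness in each dimension for
manifolds with a Lagrangian fibration. The SYZ conjecture, proved by
Engel--Mauri \cite{EM} and by OpenAI \cite{OAI}, then gives finiteness for $b_2\geq5$. That
argument needs an isotropic class, whereas Theorem \ref{main} does not.

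\begin{corollary}\label{finite}
In each dimension there are finitely many deformation types of hyperk\"ahler
manifolds with $b_2\geq4$.
\end{corollary}

{\bf Proof:} See Subsection \ref{types}. \qed

\begin{remark}
We do not obtain finiteness without a hypothesis on $b_2$. If $b_2=3$, the
normalized metric is rigid and there is nothing to average over. This case
remains open.
\end{remark}

\subsection{Trianalytic subvarieties}

A closed subset of $M$ is {\bf trianalytic} if it is complex analytic for
$I$, $J$ and $K$. Small trianalytic subvarieties would obstruct the bound on $\beta$.
We exclude them, with no assumption on $b_2$.

\begin{theorem}\label{gap}
Let $Z\subset M$ be an irreducible trianalytic subvariety of positive dimension,
the metric being normalized. Then $\vol Z\geq c(n)>0$. If the normalization
of $Z$ is a torus, its normal bundle is not flat.
\end{theorem}

{\bf Proof:} Propositions \ref{flat} and \ref{volume}. \qed

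\subsection{Earlier work}

The form $\Theta$ represents the Rozansky--Witten class of the theta graph
\cite{RW,Kap,HS}. We use the quaternionic pluripotential theory of Alesker
and Verbitsky \cite{AlV}. Dinew and Sroka \cite{DS} observed that in this theory the
hyperk\"ahler condition plays the role of non-negative bisectional curvature.

The energy is an analogue of the Kawazumi--Zhang invariant of a Riemann
surface. Lin, Shao, Wang and Yin \cite{LSWY} predicted from string duality that certain
Green function integrals on K3 surfaces are automorphic functions of the period. Our use of
\eqref{introineq} follows the use of Margulis functions in homogeneous dynamics \cite{EMM}.

Anella and H\"oring \cite{AH} applied the Demailly--P\u aun criterion to twisted
cotangent bundles of very general hyperk\"ahler manifolds, and Proposition \ref{nef} is a uniform
variant of their argument. The first step in Section \ref{families} is
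Viehweg's \cite{Vie}. Deformation finiteness for non-collapsed K\"ahler
manifolds is the subject of the recent preprint \cite{NC}, which we do not use.

\medskip

Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$. The
Laplacian is the trace of the Hessian.

\section{Hyperk\"ahler manifolds}

\subsection{Quaternionic Hermitian forms}

A hypercomplex manifold $(N,I,J,K)$ has a unique torsion-free connection $\nabla$
preserving $I,J,K$, {\bf the Obata connection}. Its $(0,1)$-part is the
$\bar\partial$-operator for each induced complex structure, and its curvature has type
$(1,1)$ for each of them.

{\bf A q-form} is a symmetric bilinear form invariant under $I,J,K$. We write
$S_q$ for the average of a symmetric form $S$ over $1,I,J,K$, so that
$Df=(\nabla df)_q$. A q-form $S$ is {\bf closed} if the $(2,0)$-form
$S(J\cdot,\cdot)+\ii S(K\cdot,\cdot)$ is $\partial$-closed. The q-form $Df$
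corresponds to a constant multiple of $\partial\partial_Jf$, and is closed.

Suppose that $\dim_\HH N=m$ and that $N$ has a parallel volume form. The Moore
determinant $\det S$ is the product of the $m$ quaternionic eigenvalues of $S$, taken with
respect to any quaternionic Hermitian metric with this volume form. Its polarization
$[S_1,\dots,S_m]$ corresponds to the wedge product of $(2,0)$-forms, and is
non-negative on semipositive forms. If $S_2,\dots,S_m$ are closed, and $f$ or $u$ has
compact support, Stokes' theorem gives
\begin{equation}\label{parts}
\int f\,[Du,S_2,\dots,S_m]=-\int[(df\cdot du)_q,S_2,\dots,S_m].
\end{equation}
See \cite{AlV} for these facts.

\subsection{The curvature form}\label{curvform}

Let $\T\subset TN$ be a parallel quaternionic subbundle with a parallel
quaternionic Hermitian metric, and $R$ its curvature. Put
$\langle A,B\rangle=-\tr_\R AB$, and
\[
\Theta(v,v)=\sum_j|R(v,e_j)|^2,\qquad p=-\frac1{16\pi^2}\langle R\wedge R\rangle ,
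\]
where $v\in TN$ and $e_j$ is an orthonormal basis of $\T$. The form $p$
represents $c_2-\frac12c_1^2$ of $(\T,I)$.

\begin{lemma}\label{closed}
$\Theta$ is a closed semipositive q-form on $N$. If $u_j,Iu_j$ form an
orthonormal basis of $\T$, then
\begin{equation}\label{trace}
\sum_jp(v,Iv,u_j,Iu_j)=\frac1{8\pi^2}\Theta(v,v).
\end{equation}
\end{lemma}

\begin{proof}
We have $R(Lu,Lv)=R(u,v)$ for $L=I,J,K$. Hence $\Theta$ is a q-form,
$\sum_jR(u_j,Iu_j)=0$, and
\[
\tfrac12\langle R\wedge R\rangle(v,Iv,u,Iu)=
\langle R(v,Iv),R(u,Iu)\rangle-|R(v,u)|^2-|R(v,Iu)|^2 .
\]
This gives \eqref{trace}. The inverse of the complex symplectic form of $\T$ is a
parallel, hence holomorphic, bivector on $(N,I)$. Its contraction with the closed
$(2,2)$-form $p$ is a $\bar\partial$-closed $(0,2)$-form. By the
$J$-invariance of $R$, this is a non-zero constant multiple of the conjugate of
the $(2,0)$-form attached to $\Theta$.
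\end{proof}

Take $N=M$ and $\T=TM$. By the $\partial\partial_J$-lemma \cite{V07},
$\Theta=ag+D\psi$ with $a>0$ constant, and rescaling gives \eqref{normal}. We
write $|R|^2=\tr\Theta$. The formula of Hitchin and Sawon \cite{HS} says that
\begin{equation}\label{HS}
\Big(\int_M|R|^2\Big)^n=c_n(\vol M)^{n-1}\int_M\sqrt{\td M}
\end{equation}
with a universal $c_n>0$. The last integral is therefore positive. It is rational with
bounded denominator, and is at most 1 by a theorem of Jiang \cite{Ji}. So
\begin{equation}\label{vol}
c\leq\vol M\leq C\qquad\text{for a normalized metric.}
\end{equation}

By \eqref{parts}, the numbers $a_j=-\int\psi[\Theta^j,g^{n-j}]$ are non-decreasing in $j$, with
$a_0=0$ and $4na_1=\int|\nabla\psi|^2$. Hence
\begin{equation}\label{energies}
\frac1{4n}\int_M|\nabla\psi|^2\leq-\int_M\psi\det\Theta\leq\E .
\end{equation}

\subsection{Periods and monodromy}\label{periods}

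Fix a component of the Teichm\"uller space. We use the following consequences
of the global Torelli theorem. There is a $\Mon$-invariant set of negative
integral classes, {\bf the MBM classes}, with two properties.
\begin{itemize}
\item The K\"ahler cone of $(M,I)$ is a connected component of the complement, in
the positive cone, of the hyperplanes orthogonal to the MBM classes of type
$(1,1)$ \cite[Theorem 6.2]{AmV1}.
\item The period map for normalized metrics is an open embedding. Its image
consists of the positive 3-planes orthogonal to no MBM class \cite[Theorem 4.9]{AmV2}.
\end{itemize}
Also, $\Mon$ has finite index in $O(H^2(M,\Z),q)$ \cite{V13}.\footnote{This holds for
$b_2=4$ as well. Fix a polarized period of Picard rank one. By the Torelli theorem, its translates under representatives of
the cosets of $\Mon$ give polarized manifolds, and each isomorphism class
arises from finitely many cosets. These manifolds lie in a bounded family, by Matsusaka's theorem,
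and in one fibre of its algebraic period map. By the local Torelli theorem there are finitely many of them.}

Let $V$ be admissible. A finite index subgroup of the integral orthogonal
group of $V$ extends by the identity on $V^\bot$ to a subgroup of $\Mon$. We
choose such a subgroup $\Gamma$, torsion-free and contained in $SO_0(V_\R)$. As $V$ is
anisotropic, $\B_V/\Gamma$ is compact.

If $b_2\geq7$, the anisotropic form $t_1^2+t_2^2+t_3^2-7t_4^2$ embeds in
$H^2(M,\Q)$ by the Hasse--Minkowski theorem. Rational points are dense in the
special orthogonal group, so every period is a limit of 3-planes lying in
admissible subspaces. If $b_2=4$ and $q$ is anisotropic, then $H^2(M,\Q)$ itself is admissible.

\begin{claim}\label{discrete}
The set $\Sigma\subset\B_V$ of 3-planes which are not periods is closed and discrete.
\end{claim}

\begin{proof}
No MBM class lies in $V^\bot$, so $\Sigma$ consists of rational points. It is closed
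and countable, hence its isolated points are dense in it. Suppose that distinct
isolated points $s_j\in\Sigma$ converge, and fix $\tau\notin\Sigma$. The directions at $s_j$ towards
other points of $\Sigma$ at bounded distance form a closed countable set. So we can
choose rational $\tau_j\to\tau$ such that the segment $[\tau_j,s_j)$ misses $\Sigma$.

The 3-planes on the geodesic through $\tau_j$ and $s_j$ share a 2-plane. It
selects a complex structure for the metric $\tau_j$, giving a projective manifold $M_j$. We may assume that the $M_j$ converge.
Points of the geodesic correspond to positive $(1,1)$-classes on $M_j$, of square 1. The class at $s_j$
is nef and big but not ample, so it defines a birational contraction.

Let $D_j$ be an effective $\R$-divisor whose class corresponds to a rational point at distance between 1
and 2 beyond $s_j$. Then $-D_j$ is relatively ample for the contraction. The classes of the $D_j$ are
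bounded, so their multiplicities are bounded, and $(M_j,\epsilon D_j)$ is klt with $\epsilon>0$
independent of $j$. By Kawamata's theorem \cite{Kaw}, some contracted curve $\ell_j$ has
$0<-\epsilon D_j\cdot\ell_j\leq2d$. Intersection with $\ell_j$ is then a bounded
integral linear form on $V$ with kernel $s_j$. There are only finitely many such
forms, a contradiction.
\end{proof}

\section{Trianalytic subvarieties and Seshadri constants}

In this section the metric is normalized. The normalization
$\tilde Z$ of a trianalytic subvariety $Z$ is smooth, and $\tilde Z\to M$ is a
totally geodesic immersion compatible with $I,J,K$ \cite{V99}. The identity $\Theta=g+D\psi$
restricts to any such immersed submanifold $Y$. In particular,
\begin{equation}\label{restr}
\int_Y\tr(\Theta|_Y)=\dim_\R Y\cdot\vol Y .
\end{equation}

\subsection{Trianalytic tori}

\begin{lemma}\label{cubic}
Let $(E,\sigma)$ be a complex symplectic space with a quaternionic structure $j$,
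such that $\sigma(ja,jb)=\overline{\sigma(a,b)}$ and $\langle a,b\rangle=\sigma(a,jb)$ is a
Hermitian metric. Let $H$ be a symmetric trilinear form, and
$H'(a,b,c)=\overline{H(ja,jb,jc)}$. If the cubics $H$ and $H'$ Poisson commute, then $H=0$.
\end{lemma}

\begin{proof}
Define products by $\sigma(a\circ b,c)=H(a,b,c)$ and $\sigma(a*b,c)=H'(a,b,c)$. Then
$a*b=-j(ja\circ jb)$, and the hypothesis reads
\begin{equation}\label{poisson}
\sigma(u\circ u,u*u)=0\qquad\text{for all }u .
\end{equation}
Suppose that $H\neq0$. We may assume that $|H(u,u,u)|$ is maximal on the unit sphere at $x$,
with $H(x,x,x)=1$. Put $y=jx$. The first order condition at the maximum gives $x\circ x=-y$. The second order
condition gives $|H(x,v,v)|\leq\frac12|v|^2$ for $v\bot x$, and hence
$|x\circ v|\leq\frac12|v|$ for $v\bot x$.

Put $z=x*x$, so that $|z|=|y\circ y|$. By \eqref{poisson}, $z\bot x$. Differentiating
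\eqref{poisson} at $x$ gives $x\circ z=x*(x\circ x)$. Therefore
$|x\circ y|=|x*y|=|x\circ z|\leq\frac12|y\circ y|$. On the other hand, the coefficient of
$t^2$ in \eqref{poisson}, for $u=x+ty$, gives $4|x\circ y|^2=1+|y\circ y|^2$. This is
a contradiction.
\end{proof}

\begin{proposition}\label{flat}
Let $T\to M$ be a totally geodesic immersion of a torus of positive dimension,
compatible with $I,J,K$. Then the pullback of $TM$ is not flat.
\end{proposition}

\begin{proof}
Let $E=T^{1,0}M$. The curvature is a real section of $\Sym^4E^*$. Identifying $T^{0,1}M$ with $E$ by $J$, we view it as the
$(0,1)$-form $v\mapsto R(v,\cdot,\cdot,\cdot)$. It represents the Atiyah class
$\alpha\in H^1(M,\Sym^3E^*)$, which satisfies $\{\alpha,\alpha\}=0$ in
$H^2(M,\Sym^4E^*)$ \cite{Kap}.

Suppose that $E|_T$ is flat. For a unitary flat bundle on a torus, harmonic forms are
parallel. So $\alpha|_T$ is represented by $v\mapsto H_v$, where $v$ is a constant vector field
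and $H_v$ is the orthogonal projection of $R(v,\cdot,\cdot,\cdot)$ to parallel cubics. The parallel form
representing $\{\alpha,\alpha\}|_T$ vanishes, so $\{H_v,H_w\}=0$ for all $v,w$. Since $R$ is real,
$H_{jv}=-H_v'$, and Lemma \ref{cubic} gives $\alpha|_T=0$.

The $(0,2)$-form attached to $\Theta$ is a contraction of $\alpha\wedge\alpha$, so it is
$\bar\partial$-exact on $T$. By \eqref{normal} it is cohomologous to the
antiholomorphic symplectic form of $T$, which is not exact.
\end{proof}

\subsection{A lower bound for the volume}

\begin{proposition}\label{volume}
An irreducible trianalytic subvariety $Z$ of positive dimension has $\vol Z\geq c$.
\end{proposition}

\begin{proof}
{\bf Step 1:} The universal cover of $\tilde Z$ is $\HH^l\times Z'$, where $Z'$ is a
product of hyperk\"ahler manifolds $Z_i$. By \eqref{restr}, the mean of $|R_{Z_i}|^2$
is at most $4n$. Then \eqref{HS} for $Z_i$ gives $\vol Z_i\geq c$, and so $\vol Z'\geq c$.

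An isometry of $Z'$ preserving $I,J,K$ has positive holomorphic Lefschetz number, hence
a fixed point. The isometry group of $Z'$ is finite. So $\pi_1(\tilde Z)$ acts faithfully on $\HH^l$ as a
crystallographic group. By Bieberbach's theorems, $\tilde Z$ has a cover of degree at most $C$
which is a flat bundle with fibre $Z'$ over a torus $T_0$. It remains to show that
$\vol T_0\geq c$ when $l>0$.

{\bf Step 2:} Let $P\in H^4(T_0,\Q)$ be the fibre integral of the product of $c_2(M)$ with the
component of top fibre degree of the vertical Todd class. Its denominator is bounded. Choose a finite
cover $T\to T_0$ trivializing the bundle, and immerse $T=T\times\{\mathrm{pt}\}$ in $M$. As a constant
4-form, $P$ equals $\chi(\OO_{Z'})$ times the average of $p|_T$. Hence $P$ is invariant under
the unit quaternions, and $|P|\leq C$ by \eqref{restr}.

Fix homogeneous generators, with integer coefficients, of the ring of $SL(4l)$-invariants of a
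4-form. Suppose that one of them, of degree $e>0$, does not vanish at $P$. In a basis of
the lattice of $T_0$ its absolute value is at least $c$. In an orthonormal basis it
is at most $C$. The ratio of these values is $(\vol T_0)^{e/l}$, and we are done.

{\bf Step 3:} Otherwise $P$ is zero or unstable. If it is unstable, Kempf's theorem \cite{Ke} gives a
canonical destabilizing flag, which is rational and is preserved by the stabilizer of $P$. The
smallest non-zero member $U$ of this flag satisfies $P|_U=0$. If $P=0$, put $U=\HH^l$. In both cases $U$
is rational and quaternionic, so it defines a subtorus $T'\subset T$ on which $c_2(M)$ vanishes. Integrating $p$ against
a power of $\omega_I$ over $T'$, we find that $TM$ is flat on $T'$. This contradicts Proposition
\ref{flat}.
\end{proof}

\subsection{Generic complex structures}

Call an induced complex structure $I$ {\bf generic} if all rational Hodge classes on $(M,I)$
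are invariant under the unit quaternions. All but countably many induced complex structures are
generic, and for these all subvarieties are trianalytic \cite{V95}.

\begin{proposition}\label{nef}
Let $I$ be generic, $E=T^{1,0}M$, and $\zeta=c_1(\OO_{\mathbb P(E)}(1))$. Then
$\zeta+a\omega_I$ is a K\"ahler class for $a^2\geq2n$, $a>0$.
\end{proposition}

\begin{proof}
The class is K\"ahler for large $a$. By the theorem of Demailly and P\u aun \cite{DP}, it is enough to show
that it has positive degree on each irreducible subvariety $Y\subset\mathbb P(E)$, for all $a$ in the
stated range. Let $Z$ be the image of $Y$ in $M$. We may assume that $\dim_\C Z=2k>0$. Let
$\tilde Y\subset\mathbb P(E|_{\tilde Z})$ be the strict transform of $Y$.

The forms of degree $m$ vanishing on $\tilde Y$ form a saturated subsheaf of $\Sym^mE|_{\tilde Z}$.
The pushforward to $M$ of its first Chern class is a rational Hodge class. It therefore has the same degree with respect to $\omega_I$
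and $-\omega_I$, and this degree is zero. A saturated subsheaf of degree zero in a Hermite--Einstein bundle of degree
zero is a parallel subbundle \cite[Chapter V]{Ko}. So $\tilde Y$ is invariant under parallel transport.

The Chern form of $\OO(1)$ is the sum of the fibrewise Fubini--Study form and a horizontal form $\rho$. At
each point, $\rho|_{\tilde Z}=g(A\cdot,\cdot)$, where $A$ commutes with $I,J,K$ and $A^*A\leq\Theta|_{\tilde Z}$. The
eigenvalues of $\rho|_{\tilde Z}$ with respect to $\omega_I$ are $\pm\lambda_1,\dots,\pm\lambda_k$, and
\[
\frac{(a\omega_I+\rho)^{2k}}{\omega_I^{2k}}=\prod(a^2-\lambda_i^2)\geq2a^{2k}-\prod(a^2+\lambda_i^2)
\geq2a^{2k}-\det\big((a^2g+\Theta)|_{\tilde Z}\big).
\]
By \eqref{parts}, the mean of the right side over $\tilde Z$ is $2a^{2k}-(a^2+1)^k$, which is positive. Integrating
first over the fibres of $\tilde Y\to\tilde Z$, we see that the degree of $Y$ is positive.
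\end{proof}

Recall that {\bf the Seshadri constant} of a class $h$ at $x$ is the infimum of
$h\cdot\ell/\operatorname{mult}_x\ell$ over the curves $\ell$ through $x$.

\begin{proposition}\label{seshadri}
There is $\epsilon_0=\epsilon_0(n)>0$ with the following property. Let $I$ be generic. Let $(M',h)$ be a
sufficiently small deformation of $(M,I,[\omega_I])$, with $h$ a real multiple of an ample class. Then the
Seshadri constant of $h$ exceeds $\epsilon_0$ at every point of $M'$.
\end{proposition}

\begin{proof}
By Proposition \ref{volume} and Bishop's compactness theorem for cycles, all subvarieties of $M'$ have
$h$-degree at least $c$. By Proposition \ref{nef} and openness, $\zeta+ah$ is K\"ahler for $a=\sqrt{2n}$. We now
follow Demailly's proof of his criterion for very ampleness.

Fix a K\"ahler form $\omega\in h$, a point $x$ and a small $t>0$. By \cite[Section 6]{De93}, there is a closed
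positive current $T\in h$ with Lelong number at least $t$ at $x$, whose absolutely continuous part satisfies
$T_{ac}^d\geq(1-t^d/h^d)\omega^d$. By the arithmetic-geometric mean inequality,
\begin{equation}\label{ac}
h^d-\int T_{ac}^j\wedge\omega^{d-j}\leq t^d,\qquad0\leq j\leq d .
\end{equation}
Let $E_s$ be the analytic set where the Lelong number of $T$ is at least $s$, and
$s_k=\inf\{s>0:\operatorname{codim}E_s\geq k\}$, so that $s_1=0$. Let $Z$ be a component of codimension $k$ of $E_s$, with
$s_k<s<s_{k+1}$. The self-intersection inequality \cite[Theorem 1.7]{De92} says that the class
$\prod_{i\leq k}(1+as_i)h^k$ contains a closed positive current which is at least
\[
\prod_{i\leq k}(s-s_i)\,[Z]+\bigwedge_{i\leq k}(T_{ac}+as_i\omega).
\]
Integrate against $\omega^{d-k}$ and use \eqref{ac}. We get $c(s_{k+1}-s_k)^k\leq(1+as_k)^kt^d$ for $k<d$. Hence
$s_d\leq Ct^{d/(d-1)}<t/2$ for a suitable $t=t(n)$, and $E_{t/2}$ is finite.

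The regularization theorem \cite[Theorem 1.1]{De92} now gives a closed positive current in $(1+at)h$, smooth outside
$E_{t/2}$, with Lelong number at least $t/2$ at $x$. Restricting it to curves, we see that the Seshadri constant is at least
$t/(2+2at)$.
\end{proof}

\section{Polarized families over a curve}\label{families}

Let $f:\X\to Y$ be a smooth family of hyperk\"ahler manifolds over a compact curve. Write $F$ for the
class of a fibre, $\Omega=\Omega^1_{\X/Y}$, and $\lambda\geq0$ for the degree of the line bundle $f_*\Omega^2_{\X/Y}$. Then
$c_1(\Omega)=n\lambda F$.

\begin{theorem}\label{height}
Let $h$ be a positive multiple of the class of a $\Q$-line bundle on $\X$, nef on each fibre, with $h^{d+1}=0$ and
$h^d\cdot F\leq C$. Suppose that on one fibre the Seshadri constant of $h$ exceeds $\epsilon_0$ at every point. Then
\[
c_2(\Omega)\cdot h^{d-1}\leq C\lambda .
\]
\end{theorem}

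\begin{proof}
{\bf Step 0:} The hypothesis on Seshadri constants is an ampleness condition on blow-ups. So it holds on all but
finitely many fibres, and we call these fibres good. By the base point free theorem and Kawamata--Viehweg vanishing on the fibres, $h$ has a
relative ample model $\bar f:\bar\X\to Y$. It is projective with canonical singularities, and so are its fibres. The crepant map $\X\to\bar\X$ is
an isomorphism outside a subset $\Xi\subset\bar\X$ of dimension at most $d-2$, which lies in the bad fibres.

{\bf Step 1:} We show that $h+C\lambda F$ is nef. For $\delta>0$, the class $h+\delta F$ is relatively ample on $\bar\X$ and has
positive top self-intersection. Take $\delta$ such that this class is a multiple of a rational class. By Riemann--Roch on $Y$, it is the class of an effective divisor $G$.

On a general fibre the multiplicities of $G$ are at most $\epsilon_0^{1-d}h^d\cdot F\leq C$. So we can choose $b\geq c$ such that
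$bG$ is a $\Q$-divisor which is klt on a general fibre. By the logarithmic form of Viehweg's semipositivity theorem
\cite[Theorem 4.13]{Ca}, applied on a log resolution to the horizontal part of the boundary, the sheaves
$\bar f_*\OO(k(K_{\bar\X/Y}+bG))$ are nef for divisible $k$. The class $K_{\bar\X/Y}+bG=bh+(n\lambda+b\delta)F$ is relatively ample,
hence it is nef. Let $\delta\to0$.

Fix $H=h+tF$, a multiple of a rational class, with $H-\lambda F$ ample on $\bar\X$. We may take $t$ arbitrarily close to $C\lambda$.

{\bf Step 2:} Put $A=2(d+1)\epsilon_0^{-1}H+n\lambda F$. Let $\ell\to\bar\X\setminus\Xi$ be a map from a smooth compact curve whose
image meets a good fibre. We claim that
\begin{equation}\label{quot}
\deg Q+A\cdot\ell\geq0
\end{equation}
for each quotient line bundle $Q$ of $\Omega|_\ell$.

Pull the family back to $\ell$, where it acquires a section. Let $\mathfrak m$ be the ideal of the section, and
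$\Omega'=\ker(\Omega|_\ell\to Q)$. Let $\mathfrak a\subset\mathfrak m$ be the preimage of
$\Omega'\subset\mathfrak m/\mathfrak m^2$; locally $\mathfrak a=(z_1^2,z_2,\dots,z_d)$. Take $k$ large with $kH$ a sufficiently
divisible integral class, and put $m=\lfloor k\epsilon_0/2\rfloor$. On a good fibre $kH$ generates $2m$-jets, and
$\mathfrak a^m\supset\mathfrak m^{2m}$. The bundle $\bar f_*\OO(kH)$ is globally generated. So the vector bundle
$\OO(kH)\otimes\OO/\mathfrak a^m$ on $\ell$ is generically generated by sections, and has non-negative degree.

This bundle is filtered, with graded pieces $\OO(kH)\otimes Q^i\otimes\Sym^j\Omega'$ for $\lfloor i/2\rfloor+j<m$. Weighted by
rank, the means of $i$ and $j$ are $2m/(d+1)$ and $(d-1)m/(d+1)$, up to $O(1)$. So its slope is
\[
kH\cdot\ell+\frac m{d+1}\big(2\deg Q+\deg\Omega'\big)+O(1).
\]
Since $\deg Q+\deg\Omega'=n\lambda F\cdot\ell$, letting $k\to\infty$ gives \eqref{quot}.

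{\bf Step 3:} Let $S$ be the intersection of $d-1$ general members of $|kH|$, for large $k$. It is a smooth
surface disjoint from $\Xi$. It meets each bad fibre in a general complete intersection curve, on which $\Omega$ is
nef by Miyaoka's generic semipositivity theorem \cite{Mi}. Together with \eqref{quot}, this shows that the twisted bundle
$\Omega\langle A\rangle$ is nef on $S$. Its second Segre class $c_1^2-c_2$ is then non-negative. As $A$ is nef,
\[
c_2(\Omega)\cdot H^{d-1}\leq c_2(\Omega\langle A\rangle)\cdot H^{d-1}\leq(n\lambda F+dA)^2\cdot H^{d-1}\leq CH^{d+1}\leq Ct .
\]
Finally, $c_2(\Omega)\cdot h^{d-1}\leq c_2(\Omega)\cdot H^{d-1}$, because $c_2\cdot h^{d-2}\geq0$ on a fibre.
\end{proof}

\section{The hypercomplex structure on the universal family}

Fix an admissible $V$, and write $\B=\B_V$. Locally over $\B\setminus\Sigma$ there is a smooth family of normalized
metrics with the given periods.

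\subsection{The harmonic connection}

Let $\tau\in\B\setminus\Sigma$, and let $L$ be an induced complex structure. It determines a geodesic through $\tau$, along which $L$ and its
holomorphic symplectic form stay fixed while the K\"ahler class moves. The derivative of the Ricci-flat K\"ahler
form is a closed primitive $(1,1)$-form, so it is harmonic. Taking $L=I,J,K$ and extending linearly, we lift each tangent
vector at $\tau$ to the family, in such a way that the derivatives of all parallel 2-forms are harmonic.

Two lifts with this property differ by a vector field preserving $\omega_I,\omega_J,\omega_K$, which is zero. We obtain a canonical
Ehresmann connection, {\bf the harmonic connection}. It preserves the fibrewise volume form.

The vertical tangent bundle $\T$ gets a metric connection $\nabla'$. It is the Levi-Civita connection along the fibres, and
$\nabla'_eu=[e,u]+\frac12g^{-1}(\operatorname{Lie}_eg)u$ for a horizontal lift $e$. Let $R'$ be its curvature, and
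$p'=-\frac1{16\pi^2}\langle R'\wedge R'\rangle$.

An oriented totally geodesic plane $\Pi\subset\B$ consists of the 3-planes containing a fixed positive vector $h$. We scale $h$
to be a K\"ahler class of the normalized metrics, and choose $I$ with $[\omega_I]=h$. The manifolds $(M,I)$ then form a
holomorphic family over the period domain $\Pi$, away from $\Sigma$. Over $\Pi$ the harmonic connection preserves $\omega_I$, since the
derivative of $\omega_I$ is harmonic and exact.

As $b_1(M)=0$, the curvature of this connection is Hamiltonian. So $\omega_I$ has a unique closed extension $\hat\omega$ over $\Pi\setminus\Sigma$ for which
horizontal and vertical vectors are orthogonal and $\hat\omega^{d+1}$ has zero fibre integral (the coupling form). Define $\beta(\tau,\Pi)$ by
\begin{equation}\label{beta}
\beta\,dA=\frac{8\pi^2}{(d-1)!}\int_Mp'\wedge\hat\omega^{d-1},
\end{equation}
where $dA$ is the hyperbolic area form of $\Pi$. This is a smooth $\Gamma$-invariant function on the bundle of oriented tangent planes of $\B\setminus\Sigma$.

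\begin{theorem}\label{super}
For each $\tau\in\B\setminus\Sigma$ and each oriented plane $\Pi\ni\tau$,
\[
(\Delta\E+\E)(\tau)\leq4(n+1)\,\beta(\tau,\Pi).
\]
\end{theorem}

The proof occupies the rest of this section.

\subsection{A hypercomplex base}

Let $U=\HH\setminus\C$, with the hypercomplex structure given by left multiplication. Write $x=z+wj$ with
$z=x_0+x_1i$, and put $y=|w|$. Let $q_0$ be the square of the K\"ahler classes of normalized metrics. Choose a basis
$v_1,\dots,v_4$ of $V_\R$ in which $q=q_0(t_1^2+t_2^2-t_3t_4)$. Define $\omega_I,\omega_J,\omega_K:U\to V_\R$ as the three
components of
\[
v_1\otimes\Im x+v_2\otimes\Im(xi)+v_3\otimes xi\bar x+v_4\otimes i .
\]
The differential of each summand has the form $u\mapsto\Im(u\,b(x))$, with $b(x)\in\HH$. Hence $\omega_J+\ii\omega_K$ is
$I$-holomorphic, and the same is true for every oriented orthonormal triple in place of $(I,J,K)$.

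Rotating $w$ rotates $\omega_J$ and $\omega_K$. For $w=y$ we have
\[
\omega_I=(x_1,x_0,|z|^2-y^2,1),\quad\omega_J=y(1,0,2x_1,0),\quad\omega_K=-y(0,1,2x_0,0).
\]
These vectors are orthogonal, of square $y^2q_0$, and their span is orthogonal to $(x_1,x_0,|z|^2+y^2,1)$. So taking the span is a map
$U\to\B$ for which $(z,y)$ are upper half-space coordinates. Changing the sign of the basis if
necessary, we may assume that the triple has the orientation of a hyperk\"ahler triple. For a function $f$ on $\B$,
\begin{equation}\label{conformal}
\Delta_U(f/y)=y^{-3}(\Delta_\B f+f).
\end{equation}

Let $\xi$ be the generator of the rotation of $w$. Along $\xi$ the class $\omega_J+\ii\omega_K$ stays in the complexified
3-plane, to first order. Being holomorphic, it does so along $I\xi$ too. So $I\xi$ projects to the direction in $\B$ determined by $I$, and
likewise for $J$ and $K$.

Over a small open set of $U$ above $\B\setminus\Sigma$, let $\pi:N\to U$ be the family of hyperk\"ahler structures with
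these K\"ahler classes. The metric on the fibre over $x$ is $g_x=yg$, where $g$ is normalized. We pull back the harmonic
connection to $N$.

\begin{proposition}\label{hyper}
Let $I,J,K$ act on vertical vectors of $N$ by the structure of the fibres, and on horizontal vectors by that of $U$.
\begin{description}
\item[(i)] This makes $N$ a hypercomplex manifold.
\item[(ii)] Its Obata connection $\nabla$ preserves $\T$ and the metric $g_x$ on $\T$.
\item[(iii)] Over a slice $\{\arg w=\mathrm{const}\}$, the form $p$ of $(\T,\nabla)$ equals $p'$.
\end{description}
\end{proposition}

\begin{proof}
(i) By the local Torelli theorem, the family of the manifolds $(M,I)$ is pulled back from a Kuranishi family by an
$I$-holomorphic map. This gives a complex structure on $N$ for which $\sigma=\omega_J+\ii\omega_K$ is a holomorphic relative form. We must check that it preserves the
horizontal distribution.

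Let $\bar u$ be a $(0,1)$-vector on $U$. The derivative of $\sigma$ along its horizontal lift is harmonic with zero
cohomology class, so it vanishes. The derivative along a lift of type $(0,1)$ vanishes too. The difference of the two lifts is
a vertical field $\eta$ for which $\iota_\eta\sigma$ is a closed $(1,0)$-form. This form is zero, so $\eta$ has type $(0,1)$, and so
does the horizontal lift. The same argument applies to $J$ and $K$.

(ii) The symmetric tensor $b=\nabla d\pi$ satisfies $b(Lu,v)=Lb(u,v)$ for $L=I,J,K$. So
$IJb(u,v)=b(Iu,Jv)=JIb(u,v)$, and $b=0$. Hence $\T$ is parallel. Since $\sigma$ is holomorphic, $\nabla^{0,1}\sigma=0$. The map
from complexified q-forms to $(2,0)$-forms is parallel and injective, so $\nabla^{0,1}g_x=0$. As $g_x$ is real, it is parallel.

(iii) Along the fibres $\nabla=\nabla'$. For the horizontal lift $e$ of a constant field and a vertical field $u$, we have
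$\nabla_eu=[e,u]+T_eu$, where $T_eu=\nabla_ue$. Thus $T_{Le}=LT_e$, and by (ii) the symmetric part of $T_e$ is
$\frac12g_x^{-1}\operatorname{Lie}_eg_x$.

Write $T_\xi=T_0+IT_1+JT_2+KT_3$, where the $T_i$ commute with $I,J,K$. The metric is constant along $\xi$, so $T_0$ is skew and
$T_1,T_2,T_3$ are symmetric. The symmetric part of $T_{I\xi}$ is $IT_0-T_1$. The variation of the metric along
$I\xi$ is the sum of a constant multiple of $g$ and a tensor $\eta(\cdot,I\cdot)$, where the 2-form $\eta$ has type $(1,1)$ for $I$, $J$ and $K$. The second
tensor has zero q-part, so $T_1$ is a scalar, constant on the fibre. The same holds for $T_2$ and $T_3$.

The skew parts of $T_{I\xi}$, $T_{J\xi}$, $T_{K\xi}$ are therefore constant imaginary quaternions. So over the slice,
$\nabla'-\nabla$ is an $\HH$-valued 1-form pulled back from the base, and $R'-R$ is an $\Im\HH$-valued 2-form pulled back from the base. It is
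orthogonal to $R$, which takes values in $\mathfrak{sp}(n)$. Its square vanishes because the slice has dimension 3.
\end{proof}

\subsection{The Laplacian of the energy}

\begin{proof}[Proof of Theorem \ref{super}]
{\bf Step 1:} Let $\Theta^N$ be the closed semipositive q-form on $N$ which Lemma \ref{closed} attaches to $(\T,g_x)$. On the
fibres it restricts to $\Theta/y$. Put $S=\Theta^N-D(\psi/y)$. This q-form is closed, and $S|_\T=g/y=g_x/y^2$.

Give $N$ the parallel volume form built from $g_x$ and the flat metric of $U$. For a function $f$ and closed q-forms $S_i$ on $N$,
\[
\frac14\Delta_U\int_Mf\,[S_1|_\T,\dots,S_n|_\T]\,d\vol_{g_x}=(n+1)\int_M[Df,S_1,\dots,S_n]\,d\vol_{g_x}.
\]
To see this, multiply by a test function on $U$ and use \eqref{parts} twice. Apply this formula to $f=\psi/y$, with $j$ of the $S_i$
equal to $\Theta^N$ and the others to $S$, and sum over $j$. The right side telescopes:
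\[
\frac14\Delta_U(\E/y)=(n+1)\int_M(\det S-\det\Theta^N)\,d\vol_{g_x}.
\]
Here $\det\Theta^N\geq0$. The vertical block of $S$ is positive definite, so taking the Schur complement gives
$\det S\leq y^{-2n}S(e,e)$, where $e$ is the horizontal lift of a unit vector. Therefore
\begin{equation}\label{first}
\frac14\Delta_U(\E/y)\leq(n+1)\int_MS(e,e)\,d\vol_g .
\end{equation}

{\bf Step 2:} Fix $x$ over $\tau$, and rotate $I,J,K$ so that $\Pi$ corresponds to $I$ at $x$. Let $e_0,\dots,e_3$ be the horizontal lifts of the
constant unit fields pointing along $\xi,I\xi,J\xi,K\xi$ at $x$. Then $e_2,e_3$ project to a basis of $T_\tau\Pi$. It is positively oriented,
because the period of $(M,I)$ is $I$-holomorphic on $U$.

The brackets $[e_a,e_b]$ are vertical, and are given by the curvature of the harmonic connection. This connection is pulled back from $\B$, so
$[e_0,e_1]=0$ over $x$. Put $\varkappa=\hat\omega(e_2,e_3)$, a function of mean zero on the fibre. With the convention $\omega_I=g(I\cdot,\cdot)$,
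the equation $d\hat\omega=0$ says that $I[e_2,e_3]=\operatorname{grad}_g\varkappa$.

Since $\nabla$ is torsion-free, $e_1=Ie_0$ and $e_3=Ie_2$, we have
$\sum\nabla_{e_a}e_a=-I[e_0,e_1]-I[e_2,e_3]$. Hence, over $x$,
\[
4\,Df(e,e)=\sum_ae_ae_af+g(\operatorname{grad}\varkappa,\operatorname{grad}f).
\]
For a q-form $P$ on $N$ put
\[
\Lambda(P)=\int_M\Big(P(e,e)+\frac\varkappa4\tr_g(P|_\T)\Big)d\vol_g .
\]
The fields $e_a$ preserve $d\vol_g$. Integrating by parts on the fibre, we get
$\Lambda(Df)=\frac14\Delta_U\int_Mf\,d\vol_g$. As $\psi$ and $\varkappa$ have mean zero and $\tr_g(S|_\T)$ is constant,
\begin{equation}\label{second}
\int_MS(e,e)\,d\vol_g=\Lambda(S)=\Lambda(\Theta^N).
\end{equation}

{\bf Step 3:} Let $u_j,Iu_j$ be a $g$-orthonormal basis of $\T$. The vectors $ye_2,ye_3$ are orthonormal for the hyperbolic metric. By \eqref{beta} and Proposition \ref{hyper} (iii),
\[
\beta=8\pi^2y^2\int_M\Big(\sum_jp(e_2,e_3,u_j,Iu_j)+\varkappa\sum_{j<k}p(u_j,Iu_j,u_k,Iu_k)\Big)d\vol_g .
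\]
By \eqref{trace}, $8\pi^2\sum_jp(v,Iv,u_j,Iu_j)=y\,\Theta^N(v,v)$. Hence $\beta=y^3\Lambda(\Theta^N)$. The theorem now follows from
\eqref{conformal}, \eqref{first} and \eqref{second}.
\end{proof}

\section{The mean value of the energy}\label{mean}

In this section, the constants implied by $O(\cdot)$ may depend on $M$, $V$ and $\Gamma$. By Claim \ref{discrete}, the set $\Sigma/\Gamma$ is finite.

\subsection{Filling the punctures}

\begin{lemma}\label{fill}
For sufficiently small $r_0>0$ the following holds. Let $\Pi$ be an oriented plane at distance at most $r_0/2$ from $s\in\Sigma$, and
$\mathbb D=\Pi\cap B(s,r_0)$. The holomorphic family over $\mathbb D\setminus\{s\}$ extends to a smooth family over $\mathbb D$, with $h$ nef on all fibres. On its total space there are a
metric connection on $\T$, with characteristic form $\tilde p$, and a closed 2-form $\tilde\omega$. They agree with $\nabla'$ and $\hat\omega$ near $\partial\mathbb D$, and satisfy
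\[
\int\tilde p\wedge\tilde\omega^{d-1}=O(1),\qquad\int\tilde\omega^{d+1}=O(1),
\]
uniformly in $\Pi$.
\end{lemma}

\begin{proof}
Fix $r>0$ such that $B(s,3r)\cap\Sigma=\{s\}$, and a plane $\Pi_0\ni s$. On the normal geodesic to $\Pi_0$ at $s$, take the two
metrics at distance $r$ from $s$. Let $M^\pm$ be the underlying complex manifolds, for the complex structure given by this geodesic.

Let $\Pi$ be close to $\Pi_0$, and choose a side $\pm$ of $\Pi$ whose interior does not contain $s$. For $\tau\in\Pi$ close to $s$, take the fibre of the
Kuranishi family of $M^\pm$ with period 2-plane $\tau\cap h^\bot$. The points of the normal segment of length $r$ from $\tau$ give $(1,1)$-classes on
this fibre. The far end is K\"ahler by openness, and the segment misses $\Sigma$ except possibly at $\tau$. By the description of the K\"ahler cone, $h$ is
nef, and it is K\"ahler if $\tau\neq s$. So our family is pulled back from this Kuranishi family. By compactness, finitely many Kuranishi families suffice, for some $r_0$.

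Trivialize them smoothly. Over an annulus along $\partial\mathbb D$, the metrics, $\nabla'$ and $\hat\omega$ depend smoothly on $\Pi$. Since $b_1(M)=0$, the form
$\hat\omega$ differs there from a closed form pulled back from $M$ by $d\eta$, with $\eta$ depending smoothly on $\Pi$. Cut off $\eta$, and interpolate
between $\nabla'$ and a product connection. The resulting forms vary in a compact set.
\end{proof}

\subsection{Equidistribution of Shimura curves}

\begin{proof}[Proof of Theorem \ref{main} (i)]
{\bf Step 1:} Take pairwise inequivalent rational positive lines in $V$. The corresponding planes project to closed totally geodesic
surfaces $Y_j$ in $\B/\Gamma$. By the theorem of Mozes and Shah \cite{MS}, they equidistribute in the bundle $\mathcal G$ of oriented tangent planes of
$\B/\Gamma$.

Use Lemma \ref{fill} to extend the local holomorphic families on $Y_j$ over the points of $\Sigma$. These families glue up to automorphisms
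acting trivially on $H^2$, which form a finite group. So they give a family $\X$ over a finite, possibly ramified, cover of $Y_j$. Passing to the cover multiplies
all the numbers below by its degree, and we suppress it.

Since $b_1(M)=0$, the fibrewise class $h$ extends to a multiple of the class of a $\Q$-line bundle on $\X$. Adding a multiple of $F$, we arrange that $h^{d+1}=0$. For
large $j$, some fibre of $\X$ is close to a fixed generic $(M,I,\omega_I)$. By Proposition \ref{seshadri} and Theorem \ref{height},
\[
c_2(\Omega)\cdot h^{d-1}\leq C\lambda\leq C\operatorname{Area}(Y_j),
\]
because the Hodge bundle is homogeneous on $\Pi$.

{\bf Step 2:} Fix $0<\epsilon<r_0/2$. Remove from $Y_j$ the discs $\mathbb D$ of Lemma \ref{fill} which pass within distance $\epsilon$ of $\Sigma$. Let $m_j$ be
their number, and $Y_j^\circ$ the remainder. Glue $p'$ and $\hat\omega$ over $Y_j^\circ$ with $\tilde p$ and $\tilde\omega$ over the discs. The first
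resulting form represents $c_2(\Omega)$, as $c_1(\Omega)^2=0$. The second represents $h+tF$, and computing its top power gives $t=O(m_j)$. Hence
\[
\int_{Y_j^\circ}\beta\,dA\leq C\operatorname{Area}(Y_j)+O(m_j).
\]

Let $\chi_\epsilon$ be the characteristic function of the set of $(\tau,\Pi)\in\mathcal G$ which are not removed by this rule. If $\tau$ is at distance $r$ from $s$,
the distance $\delta$ from $s$ to $\Pi$ satisfies $\sinh\delta=\sinh r\,|\cos\theta|$. Here $\theta$ is the angle between the normal to $\Pi$ and the direction to $s$. So the average of
$\chi_\epsilon$ over the planes through $\tau$ is
\[
w_\epsilon=\begin{cases}0,&r\leq\epsilon,\\1-\sinh\epsilon/\sinh r,&\epsilon<r<r_0,\\1,&r\geq r_0,\end{cases}
\qquad r=\operatorname{dist}(\tau,\Sigma).
\]
Each removed disc has area bounded below, so $\limsup m_j/\operatorname{Area}(Y_j)=O(\epsilon)$. The function $\chi_\epsilon\beta$ is bounded
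and continuous almost everywhere. Letting $j\to\infty$, we find that its mean over $\mathcal G$ is at most $C+O(\epsilon)$. By Theorem \ref{super},
\[
\int_{\B/\Gamma}w_\epsilon\,(\Delta+1)\E\leq C\vol(\B/\Gamma)+O(\epsilon).
\]

{\bf Step 3:} We have $(\Delta+1)(1/\sinh r)=0$, so $(\Delta+1)w_\epsilon=1$ for $r>\epsilon$, $r\neq r_0$. Apply Green's formula. The spheres $r=r_0$
contribute $O(\epsilon)$. On the spheres $r=\epsilon$ we have $w_\epsilon=0$, and the contribution is $\oint\E\,\partial_rw_\epsilon\geq0$. Therefore
\[
\int_{r>\epsilon}\E\leq C\vol(\B/\Gamma)+O(\epsilon).
\]
It remains to let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Fix a positive 3-plane $W$ orthogonal to no non-zero integral class. Choose admissible $V_j$ containing 3-planes which converge to $W$. Then the minimum of $|q|$ on the
non-zero integral classes in $V_j^\bot$ tends to infinity.

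Let $G=SO_0(H^2(M,\R))$. The spaces $\B_{V_j}/\Gamma_j$ come from closed orbits of $SO_0(3,1)$ in $(\Mon\cap G)\backslash G$. These orbits meet a fixed compact set,
so their invariant probability measures lose no mass in the limit \cite{DM}. By \cite{MS}, a subsequence converges to the invariant measure on a closed orbit
of a connected subgroup $G'$. Moreover, after replacing each $V_j$ by a translate under $\Mon$, the Lie algebra $\mathfrak g'$ contains $\mathfrak{so}(V_j)$ for all large $j$.

Fix one such $V=V_j$, and decompose $\mathfrak g'$ under $\mathfrak{so}(V)$. Its component in $V\otimes V^\bot$ is $V\otimes A$ for a real subspace $A\subset V^\bot$. Then
$\mathfrak g'$ preserves $V\oplus A$ and contains $\mathfrak{so}(V\oplus A)$. The complement of $V\oplus A$ is negative definite, so all $V_j$ with large $j$ lie in
$V\oplus A$. If this subspace were proper, they would be orthogonal to a common non-zero integral class, which is impossible. So $G'=G$.

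The energy is non-negative, and continuous on an open set of full measure. The bound in (i) therefore passes to the limit.
\end{proof}

\section{Energy and curvature}\label{curv}

We prove Theorem \ref{geometry}. In this section, constants may also depend on the bound $E$ for the energy. We write $P_t$ for the heat semigroup.

\subsection{The diameter}

The Bochner formula for a Ricci-flat metric gives $\int|\nabla R|^2\leq C\int|R|^3$. Since $|R|^2=4n+\Delta\psi$,
\[
\int|R|^3\leq4n\int|R|+\|\nabla R\|_2\|\nabla\psi\|_2 .
\]
With \eqref{vol} and \eqref{energies}, this yields $\|R\|_3\leq C$.

Let $f$ be a first eigenfunction, with eigenvalue $\mu$ and $\|\nabla f\|_2=1$. By Cheng's estimate $\mu\leq C/(\diam M)^2$, so it is enough to
bound $\mu$ from below. Assume that $\mu\leq1$. We have $|\nabla f|\leq e^{\mu t}P_t|\nabla f|$. The Li--Yau bound for the heat kernel at $t=(\diam M)^2$ then gives
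$|\nabla f|\leq C$.

Put $H=\nabla df$ and $a=\int|\nabla H|^2$. The Bochner formula gives $\|H\|_2^2=\mu$, and integration by parts gives $\|H\|_4^4\leq Ca$. As $H$ is
an eigentensor of the Lichnerowicz Laplacian,
\[
a\leq\mu^2+C\|R\|_3\|H\|_3^2\leq\mu^2+C\mu^{1/3}a^{1/3}.
\]
So $a\leq C\sqrt\mu$. By the Ricci identity, $\Theta(\nabla f,\nabla f)\leq C|\nabla H|^2$. Hence
\[
1=\int\Theta(\nabla f,\nabla f)-\int D\psi(\nabla f,\nabla f)\leq Ca+C\|\nabla\psi\|_2\|H\|_2\leq C\sqrt\mu .
\]
Thus $\mu\geq c$ and $\diam M\leq C$. In particular $\|\psi\|_2\leq C$, and for $t\leq1$ the heat kernel has two-sided Gaussian bounds of Euclidean type.

\subsection{A barrier}

On a hyperk\"ahler manifold, the Bianchi identity gives
\begin{equation}\label{qflat}
\sum_{L=1,I,J,K}R(Lv,u,u,Lv)=0\qquad\text{for all }u,v .
\end{equation}
This has two consequences. First, let $\rho=\frac12\operatorname{dist}(x,\cdot)^2$. The second variation formula, applied to linearly growing multiples of parallel fields $Lv$, gives
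$D\rho\leq g$ in the sense of distributions. Second, the curvature term of the Lichnerowicz Laplacian vanishes on q-forms. So $DP_tf$ solves the heat equation
of the connection Laplacian, and $Df\geq\phi g$ implies $DP_tf\geq(P_t\phi)g$.

\begin{lemma}\label{barrier}
Let $\gamma=1-\frac1{2n}$. For each $x\in M$ and $0<r<1$ there is a smooth function $u$ with
\[
-Cr^{-2\gamma}\leq u\leq0,\qquad g+Du\geq c\,(r^2+\rho)^{-\gamma-1}g .
\]
\end{lemma}

\begin{proof}
The measure $\nu=4n-\Delta\rho$ is the trace of $g-D\rho\geq0$, so $D\rho\geq(1-\nu)g$. Also $(d\rho\cdot d\rho)_q\leq\frac12\rho g$. For
$f_s=-e^{-\rho/s}$ and $k(t)=e^{-t}(1-t/2)$, this gives
\[
Df_s\geq s^{-1}\big(k(\rho/s)-e^{-\rho/s}\nu\big)g .
\]
Put $\eta(s)=s^{-2n}\int e^{-\rho/2s}d\nu$. Integration by parts shows that
\[
\eta(s)=-2s\frac d{ds}\Big(s^{-2n}\int_Me^{-\rho/2s}\Big),\qquad\text{so}\qquad\int_0^1\eta(s)\frac{ds}s\leq C .
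\]
For small $\delta>0$ and $s\leq1$, the Gaussian bounds give
\begin{equation}\label{piece}
DP_{\delta s}f_s\geq s^{-1}\Big(k(\rho/s)-\big(C\sqrt\delta+C_\delta\,\eta(s)\big)e^{-\rho/4s}\Big)g .
\end{equation}

The function $k$ changes sign once, and $\int_0^\infty t^\gamma k(t)\,dt=\frac12(1-\gamma)\int_0^\infty t^\gamma e^{-t}dt>0$. Hence we can fix $\delta$ so that
\[
G(\sigma):=\int_\sigma^\infty s^{-\gamma-1}\Big(k(\rho/s)-C\sqrt\delta\,e^{-\rho/4s}\Big)\frac{ds}s\geq c\,(\sigma+\rho)^{-\gamma-1}
\]
for all $\sigma>0$. Choose a constant $A$ with $AG(s)\geq C_\delta s^{-\gamma-1}e^{-\rho/4s}$, and put
\[
b(s)=\exp\Big(A\int_{r^2}^s\eta(\sigma)\frac{d\sigma}\sigma\Big),\qquad
u_0=\int_{r^2}^1b(s)\,s^{-\gamma}P_{\delta s}f_s\,\frac{ds}s .
\]
Then $1\leq b\leq C$, and $-Cr^{-2\gamma}\leq u_0\leq0$. By \eqref{piece} and the choice of $A$,
\[
Du_0\geq-\Big(\int_{r^2}^1b\,dG+G\,db\Big)g=\big(G(r^2)-b(1)G(1)\big)g\geq\big(c\,(r^2+\rho)^{-\gamma-1}-C\big)g .
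\]
Take $u=u_0/C$.
\end{proof}

\subsection{The curvature}

Let $\max|R|=r^{-2}$ be attained at $x$, and suppose that $r$ is small. Interior estimates for Ricci-flat metrics give
$|\nabla R|\leq Cr^{-3}$, so $|R|\geq\frac12r^{-2}$ on a ball $B=B(x,cr)$. From
\[
\psi=P_1\psi+4n-\int_0^1P_t|R|^2\,dt
\]
we get $\psi\leq C$ on $M$, and $\psi<-2m$ on $B$, where $m=cr^{-2}$.

Let $u$ be the function of Lemma \ref{barrier}, and $v=u-m$. For small $r$ we have $-2m\leq v\leq-m$, so
$B\subset\{\psi<v\}\subset\{\psi<-m\}$. For each smooth non-decreasing $\chi$, formula \eqref{parts} gives
\[
\int\chi(v-\psi)\big(\det(g+D\psi)-\det(g+Dv)\big)\geq0 .
\]
Let $\chi$ tend to the characteristic function of $(0,\infty)$. Using \eqref{energies}, we obtain
\[
cr=c\,r^{4n-n(2\gamma+2)}\leq\int_B\det(g+Dv)\leq\int_{\{\psi<-m\}}\det\Theta\leq\frac{\E+C}m\leq Cr^2 .
\]
So $r\geq c$. This proves Theorem \ref{geometry}. \qed

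\subsection{Deformation types}\label{types}

\begin{proof}[Proof of Corollary \ref{finite}]
Consider a sequence of deformation classes of dimension $2n$, each with an admissible subspace. By Theorems \ref{main} and \ref{geometry} and by
\eqref{vol}, they contain metrics with $|R|\leq C$, $\diam\leq C$ and $\vol\geq c$. By Cheeger--Gromov compactness and elliptic regularity, a
subsequence converges smoothly, together with $I,J,K$, to a hyperk\"ahler structure on a fixed manifold. By Kuranishi's theorem, almost all members of this
subsequence are deformations of the limit. So there are finitely many such classes. This covers all manifolds with $b_2\geq7$, and those with $b_2=4$ and $q$ anisotropic.

By Meyer's theorem, every other manifold with $b_2\geq4$ has a non-zero isotropic integral class. On a very general deformation which keeps this class of type
$(1,1)$, it is nef up to sign. It then defines a Lagrangian fibration \cite{EM,OAI}. Hyperk\"ahler manifolds of a given dimension with a Lagrangian fibration form finitely many deformation classes
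\cite[Theorem B]{EFGMS}.
\end{proof}

\end{document}
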